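\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{pretheorem}{Theorem}
\renewcommand{\thepretheorem}{\Alph{pretheorem}}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\let\Re\relax
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\mass}{mass}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\title[Sharp powers of $\log\log x$ in error terms]
{On sharp powers of $\log\log x$ in the error terms\\ for mean values of arithmetic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Extending work of Walfisz (1963) and Liu (2016), Suzuki (2018) bounded sawtooth sums with multiplicative coefficients by $(\log x)^{2\kappa/3}(\log\log x)^{\kappa/3}$, where $\kappa$ measures the size of the coefficients. We replace this by $(\log\log x)^{\max(\rho,2)+\epsilon}$, where $\rho\le\kappa$ measures how well the coefficients can be aligned with a Dirichlet character. For the multiplicative functions in the class of Balakrishnan and P\'etermann we compute $\rho$ and show that it is the true exponent whenever $\rho\ge2$. For example, the error term in $\sum_{n\le x}(\phi(n)/n)^{\beta}$ has maximal order $(\log\log x)^{\beta/2+o(1)}$ for real $\beta\ge4$, and $(\log\log x)^{|\beta|/\pi+o(1)}$ for purely imaginary $\beta$ with $|\beta|\ge2\pi$.
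\end{abstract}

\maketitle

\section{Introduction}

Let $\phi(n)$ be Euler's function and put $R(x)=\sum_{n\le x}\phi(n)-3x^2/\pi^2$. Mertens' bound $R(x)\ll x\log x$ was sharpened by Walfisz~\cite{Walfisz} and then by Liu~\cite{Liu}, who obtained
\[
R(x)\ll x(\log x)^{\frac23}(\log\log x)^{\frac13}.
\]
In the other direction, Montgomery~\cite{Montgomery} proved $R(x)=\Omega_\pm(x\sqrt{\log\log x})$ and conjectured that $R(x)\ll x\log\log x$.

Balakrishnan and P\'etermann expressed a large family of such error terms through the sawtooth function $\psi(t)=\{t\}-\frac12$.

\begin{pretheorem}[{\cite[Theorem 1]{BP}, as stated in \cite{Suzuki}}]\label{A}
Let $\alpha\in\mathbb C$, and let $f(s)=\sum b(n)n^{-s}$ converge absolutely for $\Re s>1-\delta$, where $\delta>0$. Define $a(n)$ and $v(n)$ by
\[
\sum_{n\ge1}\frac{a(n)}{n^s}=\zeta(s)\zeta(s+1)^\alpha f(s+1),\qquad
\sum_{n\ge1}\frac{v(n)}{n^s}=\zeta(s)^\alpha f(s).
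\]
There are constants $A_r$ such that the error term
\[
E(x)=\sum_{n\le x}a(n)-\zeta(2)^\alpha f(2)x-\sum_{0\le r\le\Re\alpha}A_r(\log x)^{\alpha-r}
\]
satisfies, with $y=x\exp(-(\log x)^{1/6})$,
\[
E(x)=-\sum_{n\le y}\frac{v(n)}{n}\psi\Big(\frac xn\Big)+o(1).
\]
\end{pretheorem}

The best general estimate for the last sum that we know of in the literature is due to Suzuki.

\begin{pretheorem}[{\cite[Theorem 1]{Suzuki}}]\label{B}
Let $v(n)$ be multiplicative, let $p_n$ be the $n$-th prime, and suppose that for some $C\ge2$, $\kappa\ge0$ and all $x\ge4$,
\begin{gather}
|v(p)|\le C\quad\text{for all primes }p,\tag{V1}\label{V1}\\
\sum_{n\le x}|v(n)|^2\le Cx(\log x)^C,\tag{V2}\label{V2}\\
\sum_{p_n\le x}|v(p_{n+1})-v(p_n)|\le C(\log x)^C,\tag{V3}\label{V3}\\
\sum_{n\le x}\frac{|v(n)|}n\ll(\log x)^\kappa.\tag{V}\label{V}
\end{gather}
Then for $\theta>0$, $x\ge4$ and $y\le x\exp(-(\log x)^\theta)$,
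\[
\sum_{n\le y}\frac{v(n)}{n}\psi\Big(\frac xn\Big)\ll(\log x)^{\frac{2\kappa}3}(\log\log x)^{\frac\kappa3}.
\]
\end{pretheorem}

Suzuki deduced that $E(x)\ll(\log x)^{2|\alpha|/3}(\log\log x)^{|\alpha|/3}$.

The proof of Theorem~\ref{B} treats the terms with $n\le\exp((\log x)^{2/3})$ trivially. This has two costs: the bound is a power of $\log x$, and its exponent depends only on $|v|$. Our main theorem removes both. We write $t^+=\max(t,0)$.

\begin{theorem}\label{T1}
Let $v(n)$ be a multiplicative function satisfying \eqref{V1} and \eqref{V2}. Let $\rho\ge0$ be such that, for all $A,\epsilon>0$ and $z\ge4$,
\begin{equation}\tag{P}\label{P}
\sum_{p\le z}\frac{(\Re v(p)\chi(p)p^{it})^+}{p}\le(\rho+\epsilon)\log\log z+O_{A,\epsilon}(1)
\end{equation}
for all Dirichlet characters $\chi$ of modulus at most $(\log z)^A$ and all $|t|\le(\log z)^A$. Then the following hold for every $\epsilon>0$.
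\begin{enumerate}
\item[(i)] For $y\ge2$ and uniformly for all real $x$,
\[
\sum_{n\le y}\frac{v(n)}{n}\psi\Big(\frac xn\Big)\ll(\log y)^{\rho+\epsilon}.
\]
\item[(ii)] For $x\ge16$ and $y\le\sqrt x$,
\[
\sum_{n\le y}\frac{v(n)}{n}\psi\Big(\frac xn\Big)\ll(\log\log x)^{\max(\rho,2)+\epsilon}.
\]
If \eqref{V3} also holds, this is true for $y\le x\exp(-(\log x)^\theta)$, for any $\theta>0$.
\end{enumerate}
The implicit constants depend on $C$, $\epsilon$, $\theta$ and the constants in \eqref{P}.
\end{theorem}

\begin{remark}
Conditions \eqref{V1} and \eqref{V} imply \eqref{P} with $\rho=\kappa$. Indeed, give the weight $|v(n)|/n$ to each squarefree $n$ composed of primes $p\le z$. The weighted mean of $\log n$ is $O(\log z)$, so half of the total weight $\prod_{p\le z}(1+|v(p)|/p)$ lies on $n\le z^{O(1)}$. Hence this product is $\ll(\log z)^\kappa$. Thus Theorem~\ref{T1} improves Theorem~\ref{B} for every $\kappa>0$, with no extra hypothesis. Often $\rho$ can be taken much smaller than $\kappa$.
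\end{remark}

In the setting of Theorem~\ref{A} the exponent can be computed. Put
\[
\rho_k(\alpha)=\frac1k\sum_{r=1}^k\big(\Re\alpha e^{2\pi ir/k}\big)^+,\qquad
\rho(\alpha)=\sup_{k\ge1}\rho_k(\alpha).
\]
We check in Section~\ref{S:ex} that $|\alpha|/\pi\le\rho(\alpha)\le\max(\Re\alpha,|\alpha|/2)$ and that
\begin{equation}\label{values}
\rho(\alpha)=
\begin{cases}
\Re\alpha&\text{if }|\arg\alpha|\le\pi/3,\\
|\alpha|/\pi&\text{if }\Re\alpha=0,\\
|\alpha|/2&\text{if }\alpha<0.
\end{cases}
\end{equation}
In particular $\rho(\alpha)<|\alpha|$ unless $\alpha$ is real and nonnegative.

\begin{theorem}\label{T2}
In Theorem~\ref{A}, for every $\epsilon>0$ and $x\ge16$,
\[
E(x)\ll(\log\log x)^{\max(\rho(\alpha),2)+\epsilon}.
\]
If $b(n)$ is multiplicative and $\rho(\alpha)\ge2$, which is the case for all $|\alpha|\ge2\pi$, then
\[
\sup_{X\le x\le2X}|E(x)|=(\log\log X)^{\rho(\alpha)+o(1)}\qquad(X\to\infty).
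\]
\end{theorem}

The lower bound comes from Montgomery's method, which was applied to real $\alpha$ in \cite{BP}. The main point is the matching upper bound.

\begin{remark}
One would like the exponent $\rho(\alpha)$ for every $\alpha$, and we have not been able to prove this. Our argument gives no cancellation among products of two large primes, whose reciprocals have sum of order $(\log\log x)^2$. For Euler's function we get only $R(x)\ll x(\log\log x)^{2+\epsilon}$, which falls short of Montgomery's conjecture.
\end{remark}

We use Vinogradov's method only for very large $n$, where we quote \cite{Suzuki}. For the other terms we consider factors $\ell dm$ of $n$, with $\ell$ prime and $m$ large, and let $d$ run over many divisors of one random integer $D$. If the sum over $d$ does not cancel, then $[x/m]\bmod D$ confines $[x/m]$ to few classes modulo $\ell$. For large $\ell$ this is rare, because a nonzero difference $[x/m]-[x/m']$ has $O(\log x)$ prime factors. For small $\ell$ it can be common, but then many points $(m,[x]\bmod m)$ are collinear, and these $m$ divide one integer close to a small multiple of $x$. Sums over the divisors of such an integer are governed by Euler products. This is where \eqref{P} enters.

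Several ingredients have precedents. Symmetric congruences between sums of inverses are Karatsuba's tool for short Kloosterman sums~\cite{Karatsuba}. Product sets of random primes, as a supply of divisors of one integer, appear in \cite{OpenAI}. Our count of coincidences is that of the larger sieve~\cite{GallagherL}, and the passage to a line is in the spirit of \cite{HV}. The treatment of the Euler products follows the usual proof of Hal\'asz's theorem; see \cite{GHS}. For the analogous role of characters in sums with linear phases, see \cite{GS,GL}.

\section{Notation}

The letters $p$, $\ell$ and $P$ denote primes. We write $e(t)=e^{2\pi it}$, $[t]$ for the integer part, $\bar n$ for a modular inverse, and $\E$ for expectation. Prime factors are counted with multiplicity unless called distinct. For a set $\cP$ of primes, $\lambda(\cP)=\sum_{p\in\cP}1/p$, and $\langle\cP\rangle$ is the set of positive integers composed of primes in $\cP$. The coefficients of $\zeta(s)^\alpha$ are denoted by $\tau_\alpha(n)$.

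In Sections~\ref{S:large}--\ref{S:error}, $0<\epsilon<1/10$ is fixed, $x$ is sufficiently large, and
\[
L=\log\log x,\qquad z=(\log x)^B=e^{BL},
\]
where $B=B(C,\epsilon)\ge100$ is chosen in Lemma~\ref{L3}. An integer is \emph{smooth} if all its prime factors are at most $z$, and \emph{rough} if they all exceed $z$. Implicit constants may depend on $C$ and $\epsilon$, and on the constants in \eqref{P} when it is used. The constant in the exponent of $L^{O(\epsilon)}$ depends only on $C$.

Let $u$ be the multiplicative function with $u(p^\nu)=v(p)^\nu/\nu!$. Then $|u(pn)|\le C|u(n)|$, and for any function $F$,
\begin{equation}\label{poisson}
\sum_{\substack{n\in\langle\cP\rangle\\ \Omega(n)=r}}u(n)F(n)
=\frac1{r!}\sum_{p_1,\dots,p_r\in\cP}v(p_1)\cdots v(p_r)F(p_1\cdots p_r).
\end{equation}
Put $\mass(\cE)=\sum_{n\in\cE}|u(n)|/n$. By \eqref{poisson}, $\langle\cP\rangle$ has mass at most $e^{C\lambda(\cP)}$, and its elements with at most $j$ prime factors have mass $\ll_j(1+\lambda(\cP))^j$. In particular the smooth numbers have mass $\ll L^C$. Rankin's trick with exponent $1/\log z$ gives
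\begin{equation}\label{rankin}
\mass\{n\text{ smooth}:n>\exp(L^2)\}\ll L^Ce^{-L/B}.
\end{equation}
Since $\sum_{n\le 2N}|u(n)|^2/n\ll(\log2N)^{C^2}$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{sparse}
\mass(\cE)\ll(|\cE|/N)^{1/2}(\log2N)^{C^2}\qquad(\cE\subset[N/2,2N],\ N\ge1).
\end{equation}

Suppose that the primes are split into blocks, and that a sum $\sum u(n)F(n)/n$ is restricted only by conditions on the number of prime factors in each block. After applying \eqref{poisson} to the blocks, we may \emph{keep} a prescribed number of the prime variables in a block and \emph{freeze} the others. Let $k$ be the product of the frozen variables. Since $1/r!\le1/(r-j)!$, the sum is bounded by the mass of the set of possible $k$, times the largest absolute value of the sum over the kept variables.

Finally, Vaaler's approximation (see \cite[Lemma 13]{Suzuki}) shows that for complex $g_n$, real $t_n,\vartheta$ and $H\ge1$,
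\begin{multline}\label{vaaler}
\sum_ng_n\psi(t_n+\vartheta)\ll\frac1H\sum_n|g_n|\\
+\sum_{1\le|h|\le H}\frac1{|h|}\Big(\Big|\sum_ng_ne(ht_n)\Big|+\Big|\sum_n|g_n|e(ht_n)\Big|\Big).
\end{multline}

\section{Exponential sums over large primes}\label{S:large}

Given primes $p_{i\nu}$ $(1\le i\le j,\ 1\le\nu\le S)$, let $D$ be the product of all of them. Let $\cD$ be the family of the $S^j$ products $d=p_{1\nu_1}\cdots p_{j\nu_j}$, indexed by $(\nu_1,\dots,\nu_j)$. The following lemma is used both here and in the next section.

\begin{lemma}\label{L1}
Let $0<\eta\le\frac12$, $W\ge3$ and $\eta^{-20}\log W\le S^j\le W^{1/5}$. Let $\ell$ be a prime. Let the $p_{i\nu}$ be independent random primes, each lying in any given class modulo $\ell$ with probability at most $1/W$. Then there is a random variable $\beta(\ell)\ge0$ with $\E\beta(\ell)\le(2j+1)W^{-4/5}$ and the following property. For any coefficients $|\gamma_d|\le1$ and any class modulo $D$, the integers $Y$ in that class with
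\[
\Big|S^{-j}\sum_{d\in\cD}\gamma_d\,e\Big(\frac Y{\ell d}\Big)\Big|>\eta
\]
occupy at most $\beta(\ell)\ell$ classes modulo $\ell$.
\end{lemma}

\begin{proof}
Let $k=[\log W/(10\log(1/\eta))]$. As $W\ge\eta^{-100}$, we have
\[
10\le k\le\log W,\qquad\eta^{-2k}\le W^{1/5},\qquad\eta^{20k}\le W^{-1}.
\]
If $\ell\mid D$, put $\beta(\ell)=1$. This has probability at most $jS/W\le jW^{-4/5}$.

Otherwise $e(Y/\ell d)=e(Y\bar\ell/d)e(Y\bar d/\ell)$, and the first factor is constant on the given class. Take the $2k$-th moment over $Y\bmod\ell$. It shows that $\beta(\ell)=\eta^{-2k}\varpi$ has the required property, where $\varpi$ is the proportion of $(d_1,\dots,d_{2k})\in\cD^{2k}$ with
\[
\bar d_1+\dots+\bar d_k\equiv\bar d_{k+1}+\dots+\bar d_{2k}\pmod\ell.
\]
The tuples whose last $k$ indices are a permutation of the first $k$ form a proportion at most $(k/S^j)^k\le W^{-1}$.

For any other tuple, the congruence says that a multilinear polynomial of degree $j$ vanishes at the $\bar p_{i\nu}$ (set $\bar\ell=0$ here). The polynomial is nonzero modulo $\ell$, because its coefficients are not all zero and have size at most $k<W\le\ell$. It therefore vanishes with probability at most $j/W$. This is the Schwartz--Zippel induction: if $XF_1+F_0$ vanishes, then either $F_1$ vanishes or $X$ is determined by the other variables. So the case $\ell\nmid D$ contributes at most $(j+1)W^{-4/5}$ to $\E\beta(\ell)$.
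\end{proof}

\begin{lemma}\label{L2}
Let $1\le j\le B/100$, $M\ge z$, $M^2\le X\le x$ and $L^\epsilon\le R\le\log M$. Let $I$ be the set of primes in an interval $(U,V]\subset(z,M^{1/R}]$, and let $v_0,\dots,v_j$ be functions on $I$ bounded by $C$. Then for any $N>0$,
\[
\sum_{M<P\le2M}\frac1P\Bigg|\sum_{\substack{p_0,\dots,p_j\in I\\Pp_0\cdots p_j\le N}}
\frac{v_0(p_0)\cdots v_j(p_j)}{p_0\cdots p_j}\psi\Big(\frac X{Pp_0\cdots p_j}\Big)\Bigg|
\ll\frac{L^2(1+\lambda(I))^{j+1}}{R^{j/20}\log M}.
\]
\end{lemma}

\begin{proof}
Use \eqref{vaaler} with $H=(\log x)^j$, and conjugate when $h<0$. It then suffices to prove the bound with $e$ in place of $\psi$ and $L$ in place of $L^2$, for $M^2\le X\le x^2$.

Let $J$ be the set of primes in $(U,V^3]$, so that $1\le\lambda(J)\ll1+\lambda(I)$, and extend the $v_i$ by zero. Choose the $p_{i\nu}$ independently from $J$, giving $p$ the probability $1/(p\lambda(J))$. Put
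\[
W=z^{1/2},\qquad S=[R/(12j)],\qquad\eta=(S^{-j}\log W)^{1/20}\ll LR^{-j/20}.
\]
We may assume $\eta\le\frac12$, since otherwise the bound is trivial. We have $S^j\le(\log x)^j\le W^{1/5}$, and a class modulo $\ell\in I$ has probability $\ll(\log x)/z$. So Lemma~\ref{L1} applies to every $\ell\in I$. Also $D\le M^{1/4}$, and $\ell d\le M^{1/4}$ for $d\in\cD$.

For an integer $m\in(M,2M]$ put $Y_m=[X/m]$ and
\[
T(\ell,m)=S^{-j}\sum_{\substack{d\in\cD\\ \ell d\le N/m}}\gamma_d\,e\Big(\frac{Y_m}{\ell d}\Big),\qquad
\gamma_d=C^{-j}\prod_{i=1}^jv_i(p_{i\nu_i}).
\]
The inner sum to be estimated equals
\[
(C\lambda(J))^j\sum_{\ell\in I}\frac{v_0(\ell)}\ell\big(\E T(\ell,P)+O(1/z)\big).
\]
Since $\sum_P1/P\ll1/\log M$, the values $|T|\le\eta$ and the term $O(1/z)$ are acceptable. As $|T|\le1$, it remains to prove that
\begin{equation}\label{fewlarge}
\E\sum_{\ell\in I}\frac1\ell\#\{m\in(M,2M]:|T(\ell,m)|>\eta\}\ll M(\log x)^{-2j}.
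\end{equation}

Sort the $m$ into $O(M^{1/2})$ classes $\cC$ according to $Y_m\bmod D$ and the value of $\min([N/m],[M^{1/4}])$. Within a class, the condition $\ell d\le N/m$ does not depend on $m$. Let $n_\cC(\ell)$ count the $m\in\cC$ with $|T(\ell,m)|>\eta$. Let $c_\cC(\ell)$ count the pairs $m,m'\in\cC$ with $\ell\mid Y_m-Y_{m'}$. By Lemma~\ref{L1} and Cauchy--Schwarz,
\[
n_\cC(\ell)^2\le\beta(\ell)\,\ell\,c_\cC(\ell).
\]
A nonzero difference $Y_m-Y_{m'}$ has $O(\log x)$ prime factors. Since $X\ge M^2$, each value of $Y_m$ occurs $O(1)$ times. Hence $\sum_{\ell\in I}c_\cC(\ell)\ll|\cC|^2\log x+|\cC|V$, and
\begin{align*}
\sum_\cC\sum_{\ell\in I}\frac{n_\cC(\ell)}\ell
&\le\Big(\sum_{\ell\in I}\frac{\beta(\ell)}\ell\Big)^{1/2}\sum_\cC\Big(\sum_{\ell\in I}c_\cC(\ell)\Big)^{1/2}\\
&\ll\Big(\sum_{\ell\in I}\frac{\beta(\ell)}\ell\Big)^{1/2}\big(M\sqrt{\log x}+M^{3/4}V^{1/2}\big).
\end{align*}
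The expectation of this is $\ll MW^{-2/5}\log x\le M(\log x)^{1-20j}$, which proves \eqref{fewlarge}.
\end{proof}

We can now remove all rough integers outside a set of small mass.

\begin{lemma}\label{L3}
For a suitable $B=B(C,\epsilon)$ there is a set $\cR$ of rough integers, containing $1$, with the following properties.
\begin{enumerate}
\item[(a)] For $N\ge1$ and $N^2\le X\le x$,
\[
\sum_{\substack{n\le N,\ n\notin\cR\\ n\text{ rough}}}\frac{u(n)}n\psi\Big(\frac Xn\Big)\ll L^{-C}.
\]
\item[(b)] For each $M=2^\nu z\le x$ with $\nu\ge0$, there is a set $\cR_M$ of mass $\ll L^{O(\epsilon)}\log\log M$ such that $n/P\in\cR_M$ whenever $n\in\cR$ has its largest prime factor $P$ in $(M,2M]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $j_1=\lceil40C\rceil$, $A_1=20(j_1+81C+5)$, $j_2=\lceil A_1/\epsilon\rceil$ and $B=100j_2$. Fix $M$, and consider the rough $n$ whose largest prime factor lies in $(M,2M]$. Let $\Omega(n;R)$ be the number of prime factors of $n$ not exceeding $M^{1/R}$.

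We remove three groups of integers. Each time we keep one prime $P\in(M,2M]$ and $j+1$ smaller primes, and freeze the rest, with product $k$. We then apply Lemma~\ref{L2} to $X/k$ and $N/k$. The sum is empty unless $kM\le N$, and in that case $M^2\le X/k$ as required. When summing over $M$ we use $\sum_M1/\log M\ll L$.

\emph{First group: $\Omega(n;L^{80})>j_1$.} Let $R$ be the largest number of the form $2^rL^{80}$ with $\Omega(n;R)>j_1$. There are at most $j_1$ prime factors up to $M^{1/(2R)}$. Keep all of them, and enough from $(M^{1/(2R)},M^{1/R}]$ to make $j_1+1$. The frozen primes lie in $(M^{1/(2R)},2M]$, so the possible $k$ have mass $\ll R^C$. The total is
\[
\ll L^{j_1+4}\sum_RR^{C-j_1/20}\ll L^{4-j_1}\le L^{-C}.
\]
From now on $\Omega(n;L^{80})\le j_1$, so the possible $k$ have mass $\ll L^{j_1+80C}$.

\emph{Second group: $\Omega(n;L^{A_1})\ge2$.} Lemma~\ref{L2} with $j=1$ and $R=L^{A_1}$ gives a total $\ll L^{j_1+80C+5-A_1/20}=L^{-C}$.

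\emph{Third group: the remaining $n$ with $\Omega(n;L^\epsilon)-\Omega(n;L^{80})>j_2$.} Take $j=j_2$ and $R=L^\epsilon$. Here $\lambda(I)\ll\log L$, so the total is $\ll L^{j_1+80C+4-\epsilon j_2/20}\le L^{-C}$.

Let $\cR$ consist of $1$ and the integers not removed for any $M$. Then (a) holds. An integer that was not removed has at most one prime factor up to $M^{1/L^{A_1}}$, and at most $j_1+j_2$ between this point and $M^{1/L^\epsilon}$. So the possible $n/P$ have mass $\ll(\log\log M)(\log L)^{j_1+j_2}L^{C\epsilon}$, which gives (b).
\end{proof}

\section{Sums with multiplicative functions over smooth numbers}\label{S:smooth}

In this section $X$ is an arbitrary real number, and $x$ enters only through $L$. Put
\[
A=3C^2,\qquad j=\lceil30A/\epsilon\rceil,\qquad w_0=1,\qquad w_i=\exp(L^{i\epsilon})\quad(i\ge1).
\]
Let $I_i$ be the set of primes $p\le z$ in $(w_{i-1},w_i]$. There are $O(1)$ nonempty blocks $I_i$, and $\lambda(I_i)\le\epsilon\log L+O(1)$.

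In Lemmas~\ref{L4}--\ref{L6} we fix $2\le i_0<i$ with $w_{i+2}<z$, and write
\[
w=w_{i+2},\qquad H=w_{i+1}^{j+1},\qquad G=H^2.
\]
Note that $w_1$ exceeds every fixed power of $L$, and $w$ exceeds every fixed power of $G$. Define
\begin{equation}\label{Phi}
\Phi(t)=\sum_{\ell\in I_{i_0}}\ \sum_{p_1,\dots,p_j\in I_i}\frac{v(\ell)v(p_1)\cdots v(p_j)}{\ell p_1\cdots p_j}\,e\Big(\frac t{\ell p_1\cdots p_j}\Big).
\end{equation}
The absolute values of its coefficients have sum $\ll(\log L)^{j+1}$. The next lemma describes the integers $m$ for which $\Phi(X/m)$ is not small. It uses only \eqref{V1}.

\begin{lemma}\label{L4}
Let $w\le M\le\exp(L^2)$. Let $\cE$ be a set of at least $ML^{-3A}$ integers $m\in(M,2M]$ with $|\Phi(X/m)|\ge L^{-A}$. Then there are integers $q,Z$ with $1\le q\le H$ and $|qX-Z|\le HM$ such that at least $M/H$ elements of $\cE$ divide $Z$.
\end{lemma}

\begin{proof}
Write $[X]=mY_m+r_m$ with $0\le r_m<m$, so that $Y_m=[X/m]$. Choose the primes defining $\cD$ independently from $I_i$, giving $p$ the probability $1/(p\lambda(I_i))$. Put $S=[L^\epsilon]$ and $\eta=L^{-A-1}$. Then $D\le w_{i+1}^j$.

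The primes of $I_i$ exceed every $\ell\in I_{i_0}$, so Lemma~\ref{L1} applies with $W=\ell/L^3$. Call $\ell$ \emph{regular} if $\beta(\ell)\le\ell^{-3/4}$. By Markov's inequality this fails with probability $\ll L^3w_1^{-1/20}$.

Define $T(\ell,m)$ as in the proof of Lemma~\ref{L2}, with every $v_i$ equal to $v$ and without the cutoff. For $m\in\cE$,
\[
L^{-A}\ll(\log L)^j\sum_{\ell\in I_{i_0}}\frac1\ell\big(\E|T(\ell,m)|+w_1^{-1}\big).
\]
Call $(\ell,m)$ \emph{large} if $\ell$ is regular and $|T(\ell,m)|>\eta$. It follows that
\[
\sum_{\ell\in I_{i_0}}\frac1\ell\Pr\big((\ell,m)\text{ is large}\big)\ge\eta\qquad(m\in\cE).
\]
Hence we can fix the random primes, and a number $U\in[w_1,w_{i_0}]$, so that there are at least $\eta L^{-2}U|\cE|$ large pairs with $U<\ell\le2U$ and $m\in\cE$.

Split $\cE$ according to $Y_m\bmod D$. The classes with fewer than $\eta L^{-2}|\cE|/(2D)$ elements carry at most half of these pairs. So some class $\cC$ has $|\cC|\ge M/(DU)$ and carries at least $\frac12\eta L^{-2}U|\cC|$ large pairs. For each $\ell$, the $Y_m$ occurring in these pairs occupy at most $(2U)^{1/4}$ classes modulo $\ell$. Two applications of Cauchy--Schwarz give
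\[
\sum_{U<\ell\le2U}\#\{m,m'\in\cC:\ell\mid Y_m-Y_{m'}\}
\ge\frac{(\frac12\eta L^{-2}U|\cC|)^2}{U(2U)^{1/4}}\ge3U^{2/3}|\cC|^2.
\]
Therefore there is $m_0\in\cC$ such that the set
\[
\mathcal L_m=\{U<\ell\le2U:\ell\mid Y_m-Y_{m_0}\}
\]
has at least $U^{2/3}$ elements for at least $U^{-1/3}|\cC|$ elements $m\ne m_0$ of $\cC$.

To each such $m$ attach the vector $(m-m_0,\,r_m-r_{m_0})$. For $\ell\in\mathcal L_m$,
\[
(m-m_0)Y_{m_0}+(r_m-r_{m_0})\equiv0\pmod\ell.
\]
If the vectors of $m$ and $m'$ are not parallel, every $\ell\in\mathcal L_m\cap\mathcal L_{m'}$ divides their determinant, a nonzero integer of size at most $4M^2$. Thus $|\mathcal L_m\cap\mathcal L_{m'}|\le L^3$. If $\lceil2U^{1/3}\rceil$ different directions occurred, the union of the corresponding sets would have at least $2U-O(U^{2/3}L^3)>U$ elements, which is impossible.

So one direction occurs at least $|\cC|/U\ge M/H_0$ times, where $H_0=DU^2\le H/7$. Let $(q,t)$ be the primitive integer vector in this direction with $q\ge1$. The line through $(m_0,r_{m_0})$ in this direction contains at least $M/H_0$ further points $(m,r_m)$ of the box $(M,2M]\times[0,2M)$. Hence $q\le H_0$ and $|t|\le2H_0$. On this line $K=qr_m-tm$ is constant, and $|K|\le6H_0M$. The integer
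\[
Z=q[X]-K=m(qY_m+t)
\]
has the required properties.
\end{proof}

Next we estimate sums over the divisors of such a $Z$. The jumps of $\psi$ matter here, so we use its Abel means. Put $\psi_0=\psi$, and for $\tau>0$,
\[
\psi_\tau(t)=-\sum_{h\ge1}e^{-h\tau}\frac{\sin2\pi ht}{\pi h}
=\int_{\mathbb R}\psi(t+\vartheta)\frac{2\tau\,d\vartheta}{\tau^2+4\pi^2\vartheta^2}.
\]
The kernel is an even probability density, and $\psi$ is linear between integers. Hence $|\psi_\tau|\le\frac12$ and
\begin{equation}\label{abel}
\psi_\tau(t)-\psi(t)\ll\tau/\|t\|,
\end{equation}
where $\|t\|$ is the distance from $t$ to $\mathbb Z$. Put
\[
\cM=\max\exp\Big(\sum_{p\le z}\frac{(\Re v(p)\chi(p)p^{it})^+}p\Big),
\]
the maximum being over $\chi$ of modulus at most $L^{3C}$ and $|t|\le L^{3C}$.

\begin{lemma}\label{L5}
Let $\cP$ be a set of primes in $(w,z]$. Let $c,Q$ be integers with $1\le Q\le G^2$, and let $\xi,\mu$ be real with $|\xi|\ge G^{-4}$ and $\mu\ge G^{-6}|\xi|$. Then
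\[
\sum_{m\in\langle\cP\rangle}\frac{u(m)}m\,\psi_{\mu/m}\Big(\frac{c\bar m}Q+\frac\xi m\Big)\ll(\log L)^3\cM.
\]
\end{lemma}

\begin{proof}
We may assume $(c,Q)=1$. Let $s=1/\log z+it$ and $\omega_\pm=\mu\mp2\pi i\xi$. Insert
\[
e^{-h\omega_\pm/m}=\frac1{2\pi}\int_{\mathbb R}\Gamma(s)(h\omega_\pm/m)^{-s}\,dt
\]
into the series for $\psi_{\mu/m}$, and expand in characters modulo $Q$. This gives
\[
\psi_{\mu/m}\Big(\frac{c\bar m}Q+\frac\xi m\Big)=\sum_{\chi}\int_{\mathbb R}\mathcal K(\chi,s)\chi(m)m^s\,dt,
\]
where
\[
\mathcal K=\frac{i\,\Gamma(s)}{4\pi^2}\big(\omega_+^{-s}D_+-\omega_-^{-s}D_-\big),\qquad
D_\pm=\frac1{\phi(Q)}\sum_{r\bmod Q}\chi(r)\sum_{h\ge1}\frac{e(\pm hcr/Q)}{h^{1+s}}.
\]

Suppose $Q>1$. The terms with $h>Q^2(2+|t|)$ contribute $O(1/Q)$ to $D_\pm$, by partial summation. For the others use $|\sum_r\chi(r)e(hcr/Q)|\le\sqrt{Q\,(h,Q)}$, which follows from \cite[Theorem 9.12]{MV}. We get $D_\pm\ll Q^{-1/3}\log(2+|t|)$.

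If $Q=1$, then $D_\pm=\zeta(1+s)$. This is $\ll\log(2+|t|)$ for $|t|\ge1$. For $|t|\le1$ its pole is cancelled, because $|\omega_+|=|\omega_-|$ gives $\omega_+^{-s}-\omega_-^{-s}\ll|s|\,|\omega_+|^{-\Re s}$.

Our hypotheses give $|\omega_\pm|^{-\Re s}\ll1$ and $|\arg\omega_\pm|\le\pi/2-G^{-7}$. By Stirling's formula, in both cases
\begin{equation}\label{kernel}
\mathcal K(\chi,s)\ll Q^{-1/3}\cdot
\begin{cases}|s|^{-1}&(|t|\le1),\\ |t|^{-2/5}e^{-|t|/G^7}&(|t|\ge1).\end{cases}
\end{equation}

The terms in which $m$ is $1$ or a prime contribute $O(\log L)$. By \eqref{poisson} and absolute convergence, the remaining terms contribute
\[
\sum_\chi\int_{\mathbb R}\mathcal K(\chi,s)\,(e^F-1-F)\,dt,\qquad
F=\sum_{p\in\cP}\frac{v(p)\chi(p)}{p^{1-s}}.
\]
Now $|e^F-1-F|\le|F|^2\max(1,|e^F|)$. We always have $|e^F|\ll L^C$, and $|e^F|\ll\cM$ if $Q,|t|\le L^{3C}$. Hence
\[
e^F-1-F\ll\cM\,Q^{1/3}(1+|t|)^{1/3}|F|^2.
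\]
Orthogonality and the Brun--Titchmarsh inequality give, for every $t$,
\[
\sum_\chi|F|^2\ll\phi(Q)\sum_{r\bmod Q}\Big(\sum_{\substack{p\in\cP\\p\equiv r\ (Q)}}\frac1p\Big)^2\ll(\log L)^2.
\]
By \eqref{kernel}, the ranges $|t|\le1$ and $|t|\ge G^8$ therefore contribute $\ll(\log L)^3\cM$.

For $1\le T\le G^8$, Gallagher's inequality \cite[Theorem 1]{Gallagher} gives
\[
\sum_\chi\int_{-T}^T|F|^2dt\ll T^2\phi(Q)\int_0^\infty\sum_{r\bmod Q}
\Big(\sum_{\substack{p\in\cP,\ p\equiv r\ (Q)\\ y<p\le ye^{1/T}}}\frac1p\Big)^2\frac{dy}y\ll\lambda(\cP),
\]
because the innermost sum is $\ll1/(QT)$ by counting all integers in the progression. So $T/2\le|t|\le T$ contributes $\ll T^{-1/15}\cM\log L$ when $T\ge2$. Summing over dyadic ranges completes the proof.
\end{proof}

Let $\Psi_\tau$ be defined by \eqref{Phi} with $\psi_\tau$ in place of $e$. Thus $\Psi_\tau\ll(\log L)^{j+1}$. Let $\cP^*$ be the set of all primes in $(w,z]$. For $\Delta\ge1$, call a real number $X$ \emph{$\Delta$-special} if there are integers $q,Z$ with $1\le q\le z$ and $|qX-Z|\le\Delta$ such that $Z$ is divisible by at least $L^5$ distinct primes $p\le z$.

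\begin{lemma}\label{L6}
We have
\[
\sum_{m\in\langle\cP^*\rangle}\frac{u(m)}m\Psi_0\Big(\frac Xm\Big)\ll L^\epsilon\cM.
\]
The factor $\cM$ may be omitted if $X$ is not $\exp(L^3)$-special.
\end{lemma}

\begin{proof}
Replace $X$ by $[X]+\sqrt2-1$. This changes each $\psi(X/n)$ by at most $1/n$, and hence the sum by $O(1)$. Now $|qX-Z|\gg1/q$ for all integers $q\ge1$ and $Z$.

Call $m\in\langle\cP^*\rangle$ \emph{major} if $|\Phi(hX/m)|\ge L^{-A}$ for some $1\le|h|\le L^A$, where $\Phi$ is formed with either $v$ or $|v|$. Since $\psi_\tau$ is an average of translates of $\psi$, \eqref{vaaler} gives
\begin{equation}\label{minor}
\Psi_\tau(X/m)\ll L^{1-A}\le L^{-C}\qquad(\tau\ge0,\ m\text{ not major}).
\end{equation}

\emph{Covering the major integers.} Fix $h$, the choice of $v$ or $|v|$, and $M=2^\nu w\le\exp(L^2)$. Apply Lemma~\ref{L4} to $hX$ repeatedly, each time deleting the divisors found, until fewer than $ML^{-3A}$ integers remain. This takes $O(H)$ steps. Doing so for all choices produces at most $G$ pairs $(q,Z)$, with $1\le q\le G$ and $|qX-Z|\le G\exp(L^2)$. Write $K=qX-Z$. By \eqref{rankin} and \eqref{sparse}, every major $m>1$ outside an exceptional set of mass $\ll L^{2-A+2C^2}\le L^{-2}$ satisfies
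\begin{equation}\label{covered}
m\mid Z\quad\text{and}\quad|K|\le Gm
\end{equation}
for one of the pairs. As $(m,q)=1$, we may assume that the fractions $Z/q$ are reduced and distinct.

A prime dividing both $Z$ and $Z'$, for two different pairs, divides the nonzero integer $qZ'-q'Z$, which has size at most $\exp(3L^2)$. So there are at most $G^2L^3$ such primes. The $m$ divisible by one of them have mass $\ll G^2L^{C+3}/w$, and we add them to the exceptional set. For each pair, let $\cP_Z$ be the set of the other primes of $\cP^*$ that divide $Z$. These sets are disjoint.

We also add the $m\le\exp(L^2)$ for which $\frac12<|K|/m\le G$ and $\|K/m\|\le G^{-2}$ for some pair. Each pair accounts for $\ll MG^{-2}$ such integers in $(M,2M]$. By \eqref{sparse}, the exceptional set still has mass $\ll L^{-2}$.

\emph{Smoothing.} For $1<m\in\langle\cP_Z\rangle$ put $\tau(m)=G^{-6}|K|/m$. Let $m>1$ be major and not exceptional, and let $(q,Z)$ be as in \eqref{covered}. Then $m\in\langle\cP_Z\rangle$. Each denominator $d=\ell p_1\cdots p_j$ in \eqref{Phi} is at most $G$, and $\|X/(dm)\|\ge\|K/m\|/(qd)$. Also $|K|/m\le G^3\|K/m\|$. So \eqref{abel} gives $\psi_{\tau(m)}(X/(dm))-\psi(X/(dm))\ll1/G$. Together with \eqref{minor}, this shows that the sum in the lemma equals
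\[
\sum_{(q,Z)}\ \sum_{1<m\in\langle\cP_Z\rangle}\frac{u(m)}m\Psi_{\tau(m)}\Big(\frac Xm\Big)+O(L^\epsilon).
\]

\emph{The remaining sums.} If $\lambda(\cP_Z)<1$, the integers $1<m\in\langle\cP_Z\rangle$ have mass $\ll\lambda(\cP_Z)$. By disjointness, all such pairs contribute $\ll(\log L)^{j+2}$.

There are $O(\log L)$ other pairs. If there is one at all, then $|\cP_Z|\ge w$, so the original $X$ is $\exp(L^3)$-special. For such a pair and a fixed $d$,
\[
\frac X{dm}\equiv\frac{Z\bar m}{qd}+\frac{K}{qdm}\pmod1\qquad(m\mid Z).
\]
The elements of $\langle\cP_Z\rangle$ that do not divide $Z$ are divisible by the square of a prime exceeding $w$. They have mass $\ll L^C/w$, so we may use the right-hand side for them too. Now apply Lemma~\ref{L5} with $c=Z$, $Q=qd$, $\xi=K/(qd)$ and $\mu=G^{-6}|K|$; here $|\xi|\ge G^{-4}$ because $|K|\gg1/q$. Summing over $d$ and over the pairs gives $\ll(\log L)^{j+5}\cM$.
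\end{proof}

\begin{lemma}\label{L7}
Assume \eqref{V1} and \eqref{P}. For all real $X$ and all $N\ge1$,
\[
\Sigma_z(X,N):=\sum_{\substack{n\le N\\ n\text{ smooth}}}\frac{u(n)}n\psi\Big(\frac Xn\Big)\ll L^{\rho+O(\epsilon)}.
\]
If $X$ is not $\exp(L^4)$-special, then $\Sigma_z(X,N)\ll L^{O(\epsilon)}$.
\end{lemma}

\begin{proof}
By \eqref{rankin} we may assume $N\le\exp(L^2)$. With $T=L^{4C^2}$, use the standard formula
\[
1_{n\le N}=\frac1\pi\int_{-T^2}^{T^2}n^{it}\,\frac{\sin(t\log N)}t\,dt+O\Big(\min\Big(1,\frac1{T^2|\log(n/N)|}\Big)\Big).
\]
The error term contributes $O(1)$: use \eqref{sparse} when $|\log(n/N)|\le1/T$, and the total mass $\ll L^C$ otherwise. The kernel has $L^1$-norm $\ll\log L$. So it suffices to bound the sum over all smooth $n$, with $v(p)$ replaced by $v(p)p^{it}$ for some $|t|\le T^2$. For these coefficients \eqref{P} gives $\cM\ll L^{\rho+\epsilon}$.

Given $n$, let $i_0\ge2$ be the first index such that $I_{i_0}$ contains a prime factor of $n$. Let $i>i_0$ be the first later index such that $I_i$ contains at least $j$ of them. Among the blocks $I_1,\dots,I_{i+2}$, only those with index $1$, $i_0$, $i$, $i+1$ or $i+2$ can contain $j$ or more prime factors of $n$. Each of these five gives a factor $\ll L^{C\epsilon}$ in the mass, and each of the others gives a factor $\ll(\log L)^j$. In the same way, the $n$ for which $i_0$ or $i$ does not exist, or for which $w_{i+2}\ge z$, have total mass $\ll L^{O(\epsilon)}$.

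For each of the $O(1)$ remaining pairs $(i_0,i)$, keep one prime of $I_{i_0}$, $j$ primes of $I_i$, and the whole part of $n$ composed of primes in $\cP^*$. The frozen factors $k$ have mass $\ll L^{O(\epsilon)}$, and by \eqref{rankin} we may assume $k\le\exp(L^2)$. The sum over the kept variables is that of Lemma~\ref{L6} with $X/k$ in place of $X$. If $X/k$ is $\exp(L^3)$-special with integers $q,Z$, then $X$ is $\exp(L^4)$-special with integers $q,kZ$. Both assertions follow.
\end{proof}

\section{Error term estimate}\label{S:error}

We first show that division by a large prime rarely produces a special number.

\begin{lemma}\label{L8}
Let $M\ge\exp(L^7)$ and $M^2\le X\le x$. Then $X/P$ is $\exp(L^4)$-special for $\ll M(\log x)^{-2}$ primes $P\in(M,2M]$.
\end{lemma}

\begin{proof}
Put $\Delta=\exp(L^4)$ and $J=[L^5]$. If $X/P$ is $\Delta$-special with integers $q,Z$, then $n=PZ$ satisfies $|qX-n|\le2\Delta M$. Moreover $n$ is divisible by a product $d\le z^J\le M$ of $J$ distinct primes not exceeding $z$. For each $q\le z$, the number of such $n$ is
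\[
\ll\Delta M\sum_d\frac1d\le\Delta M\frac{(\log L+O(1))^J}{J!}\le\Delta Me^{-J}.
\]
Each of them lies in $[1,x^2]$, and so has $O(\log x)$ prime factors $P$. Finally, $z\Delta e^{-J}\log x\ll(\log x)^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Write $v=g*u$. Then $g$ is multiplicative, $g(p)=0$, and
\[
\sum_{\nu\ge2}\frac{|g(p^\nu)|}{p^\nu}\ll\frac1{p^2}+\sum_{\nu\ge2}\frac{|v(p^\nu)|}{p^\nu}.
\]
There are $O(\sqrt N)$ higher prime powers in $(N,2N]$. By \eqref{V2} and Cauchy--Schwarz, the right-hand side is therefore summable over $p$. Hence $\sum_d|g(d)|/d\ll1$. We have
\begin{equation}\label{conv}
\sum_{n\le y}\frac{v(n)}n\psi\Big(\frac xn\Big)=\sum_{d\le y}\frac{g(d)}d\,\Sigma\Big(\frac xd,\frac yd\Big),\qquad
\Sigma(X,N)=\sum_{n\le N}\frac{u(n)}n\psi\Big(\frac Xn\Big).
\end{equation}

For (i), we may assume that $y$ is large. Use Section~\ref{S:smooth} with the parameter $L=(\log y)/B$, so that $z=y$. Every $n\le y$ is then smooth, and Lemma~\ref{L7} gives the claim after rescaling $\epsilon$.

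For (ii) with $y\le\sqrt x$, it suffices by \eqref{conv} to bound $\Sigma(X,N)$ for $1\le N^2\le X\le x$. Split each integer into its smooth and rough parts. The smooth numbers have mass $\ll L^C$, so Lemma~\ref{L3}(a) gives
\[
\Sigma(X,N)=\sum_{n\in\cR,\ n\le N}\frac{u(n)}n\,\Sigma_z\Big(\frac Xn,\frac Nn\Big)+O(1).
\]
For $n>1$ write $n=Pn'$ with $M<P\le2M$ and $n'\in\cR_M$, as in Lemma~\ref{L3}(b).

The integer $1$ and the $n$ with $M<\exp(L^7)$ have mass $\ll L^{O(\epsilon)}$. By Lemma~\ref{L7} they contribute $\ll L^{\rho+O(\epsilon)}$.

The other $n$ have mass $\ll L^{O(\epsilon)}\sum_M(\log\log M)/\log M\ll L^{2+O(\epsilon)}$. Those for which $X/n$ is not $\exp(L^4)$-special contribute $\ll L^{2+O(\epsilon)}$, again by Lemma~\ref{L7}. For the rest, note that $n\le N$ implies $X/n'\ge M^2$. By Lemma~\ref{L8} they contribute $\ll\sum_ML^{O(1)}(\log x)^{-2}\ll1$. This proves (ii) for $y\le\sqrt x$.

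Finally assume \eqref{V3}. By \cite[Lemma 14]{Suzuki} with $A=1$, for large $x$ we have
\[
\sum_{M<n\le M'}v(n)\psi\Big(\frac xn\Big)\ll\frac M{\log x}
\]
whenever $M<M'\le2M$ and $x^{1/5}\le M\le x(\log x)^{-12C-16}$. Partial summation and dyadic subdivision give
\begin{equation}\label{tail}
\sum_{y_1<n\le y}\frac{v(n)}n\psi\Big(\frac xn\Big)\ll1\qquad\big(x^{1/5}\le y_1\le y\le x\exp(-(\log x)^\theta)\big).
\end{equation}
Taking $y_1=\sqrt x$ completes the proof.
\end{proof}

\section{The Balakrishnan--P\'etermann class}

The function $\tau_\alpha$ satisfies \eqref{V1}--\eqref{V3}, and \eqref{V} with $\kappa=|\alpha|$ \cite[Lemma 16]{Suzuki}. It remains to verify \eqref{P}.

\begin{lemma}\label{L9}
The function $\tau_\alpha$ satisfies \eqref{P} with $\rho=\rho(\alpha)$.
\end{lemma}

\begin{proof}
We have $\tau_\alpha(p)=\alpha$. The primes up to $z_0=\exp((\log z)^\epsilon)$ contribute at most $|\alpha|\epsilon\log\log z+O(1)$. The modulus of $\chi$ and $|t|$ are bounded by a fixed power of $\log z_0$. By the Siegel--Walfisz theorem and partial summation, the other primes contribute
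\[
\int_{\log z_0}^{\log z}\rho_k(\alpha e^{ity})\frac{dy}y+O(1),
\]
where $k$ is the order of $\chi$. Where $|t|y\le1$, we have $\rho_k(\alpha e^{ity})\le\rho(\alpha)+O(|t|y)$. Where $|t|y\ge1$, integrate by parts. The function $\vartheta\mapsto\rho_k(\alpha e^{i\vartheta})$ is bounded and $2\pi$-periodic, and its mean is $|\alpha|/\pi=\lim_{r\to\infty}\rho_r(\alpha)\le\rho(\alpha)$. Thus the integral is at most $\rho(\alpha)\log\log z+O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Since $v=b*\tau_\alpha$, Theorem~\ref{A} gives
\begin{equation}\label{Econv}
E(x)=-\sum_{d\le y}\frac{b(d)}d\sum_{n\le y/d}\frac{\tau_\alpha(n)}n\psi\Big(\frac{x/d}n\Big)+o(1).
\end{equation}
As in \cite{Suzuki}, each inner sum lies in the range allowed by $\theta=1/6$. The upper bound follows from Theorem~\ref{T1}, Lemma~\ref{L9} and the convergence of $\sum|b(d)|/d$.

Now let $b$ be multiplicative. For odd $k\ge3$ we have $\rho_k(\alpha)=\rho_{2k}(\alpha)$. Indeed, the $k$-th roots of unity sum to zero, and together with their negatives they form the $2k$-th roots of unity. So it suffices to prove, for large $X$, that
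\begin{equation}\label{lower}
1+\sup_{X\le x\le2X}|E(x)|\gg_k(\log\log X)^{\rho_k(\alpha)}\qquad(k=1\text{ or }k\text{ even}).
\end{equation}

Put $V_p=\sum_{\nu\ge1}v(p^\nu)p^{-2\nu}$. Then $\sum_p|pV_p-\alpha/p|<\infty$. Choose $p_0$ such that $|pV_p|\le\frac12$ for $p>p_0$. If $k=1$, let $q=1$ and $\chi=1$. If $k$ is even, take a prime $q>p_0$ with $q\equiv k+1\pmod{2k}$, and a character $\chi$ modulo $q$ of order $k$. This character is odd, because $(q-1)/k$ is odd. In both cases
\[
B_\chi=\sum_{c=1}^q\chi(c)\psi(c/q)\ne0.
\]
For odd $\chi$ this is the non-vanishing of $L(1,\bar\chi)$.

Let $N$ be the product of the primes $p\le p_0$ with $V_p=-1$ and of the primes $p_0<p\le\frac1{10}\log X$ with $\Re\alpha\chi(p)>0$. Then $(N,q)=1$, and $N\le X^{1/8}$ for large $X$.

In \eqref{Econv}, consider the terms with $dn>X^{1/4}$. Use \eqref{tail} when $d\le x^{1/100}$. For larger $d$ use the trivial bound and $\sum_{d>x^{1/100}}|b(d)|/d\ll x^{-\delta/200}$. This gives
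\[
E(x)=-\sum_{n\le X^{1/4}}\frac{v(n)}n\psi\Big(\frac xn\Big)+O(1)\qquad(X\le x\le2X).
\]
Fix $c$, and average over the points $x=N(r+c/q)\in[X,2X]$ with $r\in\mathbb Z$. By the identity $\sum_{r\bmod m}\psi((t+r)/m)=\psi(t)$, the average of $\psi(x/n)$ is
\[
\frac{(n,N)}n\,\psi\Big(\frac{cN}{(n,N)q}\Big)+O\Big(\frac{nN}X\Big).
\]
Since $\sum_{n\le t}|v(n)|\ll t(\log2t)^{|\alpha|}$, the errors contribute $O(1)$, and so does extending the sum to all $n$. Multiplying by $\chi(c)$ and summing over $c$, we obtain
\begin{align*}
1+\sup_{X\le x\le2X}|E(x)|&\gg\Big|B_\chi\sum_{n\ge1}\frac{v(n)\,(n,N)\,\chi((n,N))}{n^2}\Big|\\
&=|B_\chi|\prod_{p\nmid N}|1+V_p|\prod_{p\mid N}|1+\chi(p)pV_p|.
\end{align*}
By the choice of $N$, the factors with $p\le p_0$ are nonzero and independent of $X$. Hence the product is
\[
\gg\exp\Big(\sum_{p\le\frac1{10}\log X}\frac{(\Re\alpha\chi(p))^+}p\Big)\gg(\log\log X)^{\rho_k(\alpha)},
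\]
by Mertens' theorem for progressions. This proves \eqref{lower}.
\end{proof}

\section{Examples}\label{S:ex}

We first check the values of $\rho(\alpha)$ given in the introduction. We have $\rho_1(\alpha)=(\Re\alpha)^+$ and $\rho_k(\alpha)\to|\alpha|/\pi$. For $k\ge2$,
\[
\rho_k(\alpha)=\frac1{2k}\sum_{r=1}^k|\Re\alpha e(r/k)|\le\frac{|\alpha|}2,
\]
with equality when $k=2$ and $\alpha$ is real. For real $t$ and even $k$,
\[
\rho_k(it)=\frac{|t|}k\cot\frac\pi k\le\frac{|t|}\pi,
\]
and odd $k\ge3$ give the same values as $2k$. These facts prove \eqref{values} and the inequalities stated before it.

\begin{theorem}\label{T3}
Let $\alpha\in\mathbb C$, and let $a(n)$ be one of
\[
\Big(\frac{\sigma(n)}n\Big)^\alpha,\qquad\Big(\frac n{\phi(n)}\Big)^\alpha,\qquad\Big(\frac{\sigma(n)}{\phi(n)}\Big)^{\alpha/2}.
\]
Then, with suitable constants $A$ and $A_r$, for $x\ge16$ and $\epsilon>0$,
\[
\sum_{n\le x}a(n)=Ax+\sum_{0\le r\le\Re\alpha}A_r(\log x)^{\alpha-r}+O\big((\log\log x)^{\max(\rho(\alpha),2)+\epsilon}\big).
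\]
If $\rho(\alpha)\ge2$, the error term is not $O((\log\log x)^{\rho(\alpha)-\epsilon})$ for any $\epsilon>0$.
\end{theorem}

\begin{proof}
By \cite[Lemma 17]{Suzuki} and its proof, these functions satisfy the hypothesis of Theorem~\ref{A}. They are multiplicative, so $b(n)$ is multiplicative too. Apply Theorem~\ref{T2}.
\end{proof}

Taking $\alpha=-\beta$ in the second example and using \eqref{values} gives the two results quoted in the abstract. The case $\alpha=-1$ gives $R(x)\ll x(\log\log x)^{2+\epsilon}$, since both $R(x)/x$ and the error term for $\phi(n)/n$ equal $-\sum_{n\le x}\mu(n)\psi(x/n)/n+O(1)$.

\end{document}
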